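# Learning Halfspaces on the Hypercube with Optimal Robustness in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider learning a halfspace over $\{\pm1\}^d$ when an adversary may replace an $\varepsilon$-fraction of the labeled examples. For Gaussian examples, error $O(\varepsilon)$ is known to be achievable in polynomial time. For uniform examples on the hypercube, the best published polynomial-time guarantee is a small power of $\varepsilon$, even if only the labels are corrupted.

We give a $\mathrm{poly}(d,1/\varepsilon)$-time improper learner with error $O(\varepsilon)$, which is optimal up to a constant factor. It also works under every unknown distribution on the hypercube with min-entropy $d-O(\log d)$. Our main tool is a randomized form of the fourth-moment filter from robust covariance estimation. It extracts from any sufficiently dense set of examples a piece that is well behaved outside a subspace of logarithmic dimension, without concentrating the noise in that piece.

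## 1 Introduction

### 1.1 Background

A halfspace is a function $f(x)=\mathrm{sgn}(w\cdot x-b)$. Halfspaces can be learned from clean examples by linear programming. With adversarial noise and an arbitrary distribution, even weak learning is hard under plausible assumptions [Dan16]. Work on noisy halfspaces has therefore centered on two benchmark distributions, the Gaussian and the uniform distribution on the hypercube.

For the Gaussian, polynomial-time algorithms reach error $O(\varepsilon)$ at noise rate $\varepsilon$ [ABL17, DKS18]. For the hypercube, Kalai, Klivans, Mansour and Servedio [KKMS08] reach this error under label noise, but in time $d^{\mathrm{poly}(1/\varepsilon)}$. This leaves the following question.

**Question 1.1.** *Uniform examples from $\{\pm1\}^d$ are labeled by an unknown halfspace, and an adversary then replaces an $\varepsilon$-fraction of them. Can a hypothesis with error $O(\varepsilon)$ be found in time $\mathrm{poly}(d,1/\varepsilon)$?*

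Methods based on Chow parameters give error $2^{-\Omega(\sqrt[3]{\log(1/\varepsilon)})}$ [DDFS14, DKS18]. The best published guarantee we know of is $\varepsilon^{\Omega(1)}$, due to Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV25]. Their exponent for label noise is $1/25$. We answer Question 1.1 affirmatively.

### 1.2 Our Techniques

Smooth boosting reduces the question to weak learning. We are given a reweighting of the sample in which no point has more than $1/\varepsilon$ times its original weight, and in which the noise rate is a small constant. We must predict with inverse-polynomial advantage. Any dependence of the tolerable noise rate on $\varepsilon$ would reappear in the final error.

Our starting point is the filter of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart [DKKLMS16]. In its covariance version, an eigenvalue computation on the fourth moments has two possible outcomes. Either all normalized quadratic polynomials have small variance, or it finds a polynomial $s$ whose tail consists mostly of outliers and can be deleted.

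After reweighting, the tail of $s$ may consist of clean points. We therefore multiply the weights by $1+\delta s$ or $1-\delta s$, according to a fair coin. This preserves the expected weight of the outliers, but costs entropy. If most of the variance of $s$ comes from outliers, we charge the step to their entropy, which is small. Otherwise the step raises a log-determinant potential of the clean points by much more than it costs, and concentration on the cube bounds that potential. The process ends at a piece with bounded fourth moments outside $O(\log(d/\varepsilon))$ exceptional directions.

We can afford an exhaustive search over that many directions. However, the target's weights may be exponentially large, so we need the right subspace to exponential precision. We obtain it by local search. If the target is close to the current subspace, we find a weak hypothesis. If it is far, $\ell_1$-regression finds a vector far from the subspace that is nearly orthogonal to most examples, and we exchange it into the subspace. The cube admits only logarithmically many well-separated vectors of this kind, so the dimension stays small. Each exchange doubles a bounded volume, so the search ends.

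### 1.3 Our Results

A distribution $D$ on $\{\pm1\}^d$ is *$\Lambda$-smooth* if $D(x)\le\Lambda2^{-d}$ for all $x$. The uniform distribution is $1$-smooth, and its restriction to any set of density $1/\Lambda$ is $\Lambda$-smooth.

**Theorem 1.2.** *Let $f$ be an unknown halfspace and $D$ an unknown $\Lambda$-smooth distribution on $\{\pm1\}^d$. There is a polynomial-time algorithm that takes $\varepsilon,\tau,\Lambda$ and an $\varepsilon$-corrupted set of $\mathrm{poly}(d,\Lambda,1/\varepsilon)\log(2/\tau)$ labeled examples. With probability $1-\tau$, it outputs a circuit $h$ with*
$$\Pr_{x\sim D}[h(x)\ne f(x)]\le C\varepsilon,$$
*where $C$ is an absolute constant.*

Error $\Omega(\varepsilon)$ is unavoidable even for $\Lambda=1$, because the adversary can make a conjunction of $\lceil\log_2(2/\varepsilon)\rceil$ literals look constant. The theorem also gives a constant-factor approximation for agnostic learning.

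**Corollary 1.3.** *Let $(x,y)$ be random, with $x$ having a $\Lambda$-smooth distribution, and let $\mathrm{opt}$ be the least error of a halfspace. A hypothesis with error $O(\mathrm{opt})+\varepsilon$ can be found with probability $1-\tau$ in time $\mathrm{poly}(d,\Lambda,1/\varepsilon,\log(1/\tau))$.*

A short reduction extends the result to Gaussians that have been truncated to an arbitrary unknown set.

**Corollary 1.4.** *Theorem 1.2 holds, with a randomized hypothesis, for every distribution on $\mathbb R^d$ whose density is at most $\Lambda$ times that of $\mathcal N(0,I)$.*

Unlike the hypothesis of [CKSV25], ours is not itself a halfspace. The constant $C$ and the exponent in the running time are large. We leave open a proper learner with error $O(\varepsilon)$, and an approximation ratio close to $1$ in Corollary 1.3.

### 1.4 Discussion and Related Work

The paper [DKKLMS16] studies unsupervised estimation. Its filter was brought to halfspaces and polynomial threshold functions in [DKS18]. Later filtering methods give near-optimal error on the cube under contamination, in time $d^{\mathrm{poly}(1/\varepsilon)}$ [KSTV25]. The algorithm of [CKSV25] rests on the critical index of the target and on the Berry–Esseen theorem. We use neither, which is why the marginal can be unknown. Kou and Meka [KM25] study a smoothed benchmark on the cube. Two recent papers [DKM26, Zhe26] treat general halfspaces with label noise under log-concave marginals.

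Several of our ingredients have precedents.

- Klivans, Long and Servedio [KLS09] combined smooth boosting [Ser03] with outlier removal for log-concave distributions. Our booster is a variant of MadaBoost [DW00].
- Reweighting a measure by a martingale, at a cost in entropy, is the idea of stochastic localization [Eld13, Eld20]. We drive it by the quadratic polynomials of the filter, in the presence of outliers.
- Volume potentials were used for outlier removal in [BFKV98, DV04], and determinant-increasing exchanges appear in [AK08].
- Lemma 4.3 is a second-moment relative of Chang's lemma [Cha02].

### 1.5 Organization

Section 2 fixes notation, and Section 3 describes the obstacles. Section 4 derives Theorem 1.2 from a weak learner, whose two parts are given in Sections 5 and 6. Appendix A proves a sampling lemma and the corollaries.

## 2 Preliminaries

### 2.1 Basic Notation

Put $n=d+1$ and prepend a constant coordinate, so that examples lie in $\mathcal X=\{1\}\times\{\pm1\}^d$ and halfspaces are homogeneous. We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. For symmetric $A$, let $p_A(x)=x^TAx-\mathrm{tr}A$. Let $[t]_T$ denote $t$ clipped to $[-T,T]$.

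The input is $(x_i,y_i)_{i\in[N]}$. A *measure* $\rho$ is a nonnegative weighting of $[N]$. Its total mass is $|\rho|$, and $\int\phi\,d\rho=\sum_i\rho(i)\phi(x_i,y_i)$. We set
$$M_\rho=\int(xx^T-I)\,d\rho,\qquad\text{so that}\qquad\langle A,M_\rho\rangle=\int p_A\,d\rho.$$

### 2.2 The Adversary

We use the nasty noise model of [BEK02].

**Definition 2.1.** A multiset $S$ of $N$ independent examples is drawn from $D$ and labeled by $f$. An adversary inspects it and replaces at most $\varepsilon N$ labeled examples by arbitrary elements of $\mathcal X\times\{\pm1\}$. The result is *$\varepsilon$-corrupted*. We write $G$ for the untouched indices and $E$ for the others.

### 2.3 Standard Facts

**Fact 2.2** ([MTT61]). *Every halfspace on $\mathcal X$ equals $\mathrm{sgn}(w^*\cdot x)$ for an integer vector $w^*$ with $|w^*\cdot x|\ge1$ on $\mathcal X$ and $\|w^*\|\le W=2^{O(n\log n)}$.*

**Fact 2.3** (Hanson–Wright; see [RV13]). *For uniform $x\in\{\pm1\}^d$ and an absolute constant $c>0$,*
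$$\Pr[|p_A(x)|>t]\le2\exp\big(-c\min\{t^2/\|A\|_F^2,\ t/\|A\|\}\big).$$

**Fact 2.4** (see [AB99]). *Consider a class of sets with VC dimension $k$. Each of the following holds with probability $1-\tau$.*

1. *A sample of size $O((k+\log(1/\tau))/\gamma^2)$ estimates the measure of every set to within $\gamma$.*
2. *A sample of the same size meets every set of measure greater than $\gamma$.*

*The sets given by a fixed Boolean function of $j$ halfspaces in $\mathbb R^m$ have VC dimension $O(j(m+1)\log(2j))$.*

### 2.4 Parameters

Let
$$B=\lceil n\Lambda/\varepsilon\rceil,\qquad K=\lceil C_0\ln B\rceil.$$
Then $2^{O(K)}$ is polynomial. We choose absolute constants $C_0,\lambda,\kappa,\alpha,R,\nu$ in this order, each depending only on the earlier ones. The last, $\nu\le10^{-3}$, is the noise rate that the weak learner tolerates.

We assume that $\varepsilon$ is sufficiently small in terms of these constants, since otherwise Theorem 1.2 is trivial. In particular, $B$ exceeds any given function of them.

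## 3 Simpler Attempts, and Where They Stop

This section is motivation only.

**Localize to a band.** The Gaussian algorithms restrict attention to a thin band around the current hyperplane, whose mass is proportional to its width. On the cube, the hyperplane $x_1=x_2$ alone contains half of the points.

**Delete the tails.** Take $k\approx\log(1/\varepsilon)$ disjoint blocks of $k$ coordinates. Set one random block to all ones and leave the other coordinates uniform. This distribution is $2^k$-smooth. Along the unit indicator vector of any block, its second moment is at most $2$ and its fourth moment is at least $k$. Every point lies in one of these tails. A filter that deletes tails one at a time keeps only a few blocks, and the adversary can place all its noise there.

**Compute the exceptional directions once.** Suppose that $x_1=x_2$ on 99% of the weight, and that $w^*=L(e_1-e_2)+w'$ with $L$ huge. The second moments locate $e_1-e_2$ only approximately. The error, multiplied by $L$, overwhelms $w'$.

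## 4 Robustly Learning a Halfspace, via Boosting

We first isolate the property of the clean sample that we need. Call a symmetric matrix $A$ *admissible* if $\|A\|\le1$ and $\|A\|_F^2\le K$.

**Definition 4.1.** The multiset $S$ is *good* if, for every admissible $A$, at most $B^{-10}N$ of its points have $|p_A(x)|>K/4$.

**Lemma 4.2.** *If $C_0$ is large enough and $N\ge B^{23}\log(2/\tau)$, then $S$ is good with probability $1-\tau/3$.*

The proof is in Appendix A. Call a measure *light* if it is supported on $G$, has mass at most $1.01$, and gives each index weight at most $B^4/N$.

**Lemma 4.3.** *Let $S$ be good and $\rho$ light.*

1. *For admissible $A$, we have $|\langle A,M_\rho\rangle|\le K|\rho|/4+2B^{-5}$.*
2. *The eigenvalues $m_j$ of $M_\rho$ satisfy $m_j\ge-1.01$ and $\sum_j\min\{|m_j|,m_j^2\}\le K$.*

*Proof.* The points with $|p_A|>K/4$ have $\rho$-mass at most $B^{-6}$, and $|p_A|\le2n\le2B$ everywhere. This gives (1).

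For (2), the lower bound follows from $M_\rho\succeq-|\rho|I$. Let $Z$ be the sum, and let $A$ be $M_\rho$ with its eigenvalues clipped to $[-1,1]$. Then $\langle A,M_\rho\rangle=Z\ge\|A\|_F^2$. If $Z>K$, the matrix $\sqrt{K/Z}\,A$ is admissible and has inner product $\sqrt{KZ}>K$ with $M_\rho$. This contradicts (1). ∎

The main work is in the following weak learner.

**Proposition 4.4.** *There is a class $\mathcal H$ of efficiently computable functions $\mathcal X\to[-1,1]$, depending only on $n$ and $B$, with $\log|\mathcal H|\le B^{O(1)}$ and the following property. Let $S$ be good, and let $\mu_0$ be a probability measure with all weights at most $\nu/(\varepsilon N)$. Then a polynomial-time algorithm finds, with probability at least $1/2$, an $h\in\mathcal H$ with $\int y\,h(x)\,d\mu_0\ge B^{-2}$.*

*Proof of Theorem 1.2.* Assume that $S$ is good. Start from the function $F=0$. In each round, put $\omega_i=\min\{1,\max\{0,1-y_iF(x_i)\}\}$.

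- If $\sum_i\omega_i\le\varepsilon N/\nu$, output $\mathrm{sgn}(F)$.
- Otherwise, apply Proposition 4.4 to $\mu_0=\omega/\sum_i\omega_i$, and replace $F$ by $F+B^{-3}h$.

The correlation of $h$ can be checked. By repetition, each round therefore fails with probability at most $\tau B^{-7}$.

Let $\ell(z)=\int_z^\infty\min\{1,\max\{0,1-t\}\}\,dt$. This function is nonnegative, $\ell'$ is $1$-Lipschitz, and $\omega_i=-\ell'(y_iF(x_i))$. Hence each round lowers $N^{-1}\sum_i\ell(y_iF(x_i))$ by at least
$$B^{-3}\cdot(\varepsilon/\nu)\cdot B^{-2}-B^{-6}/2\ \ge\ B^{-6}/2.$$
The initial value is $1/2$, so there are at most $B^6$ rounds.

Misclassified points have $\omega_i=1$. The output thus errs on at most an $\varepsilon/\nu$ fraction of the input, and on at most an $\varepsilon/\nu+\varepsilon$ fraction of $S$. It belongs to a fixed class of at most $(|\mathcal H|+1)^{B^6}$ functions. Take $N\ge B^{O(1)}\log(2/\tau)$. By Hoeffding's inequality and a union bound, with probability $1-\tau/3$ every function in this class has error under $D$ within $\varepsilon$ of its error on $S$. The theorem follows. ∎

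For the rest of the main text, $S$ is good and $\mu_0$ is as in Proposition 4.4. In particular, $\mu_0(E)\le\nu$ and $\mu_0(i)\le B/N$.

## 5 Finding a Regular Piece, via a Random Filter

**Definition 5.1.** A probability measure $\pi$ and a subspace $U\subseteq\mathbb R^n$ form a *regular pair* if:

1. $\pi(i)\le4B^2/N$ for all $i$, and $\pi(E)\le20\nu$;
2. $U$ has codimension at most $16K$;
3. every $v\in U$ has $\mathbb E_\pi|v\cdot x|\ge\kappa\|v\|$ and $\mathbb E_\pi(v\cdot x)^2\le3\|v\|^2$.

**Proposition 5.2.** *With probability at least $0.7$, Algorithm 1 returns a measure $\pi$ from which a regular pair $(\pi,U)$ can be computed in polynomial time.*

### 5.1 The Algorithm

For a measure $\mu$ and a symmetric matrix $A$, define
$$\Gamma=3I+\int xx^Td\mu,\qquad\|A\|_\Gamma=\|\Gamma^{1/2}A\Gamma^{1/2}\|_F,\qquad\mathcal V(A)=\min_b\int(p_A-b)^2d\mu.$$
A *splitter* for $\mu$ is a polynomial $s=p_A-b$ such that $b$ and the entries of $A$ are multiples of $B^{-10}$, $|b|\le n$, and
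$$\|A\|_\Gamma\le1,\qquad\Big|\int s\,d\mu\Big|\le B^{-5},\qquad\int s^2d\mu\ge\lambda.$$
Since $\|A\|_F\le1/3$ and $\|xx^T-I\|_F\le n$, a splitter has $|s|\le2n$ on $\mathcal X$.

**Lemma 5.3.** *Let $1/2\le|\mu|\le1.01$. In polynomial time, we can either find a splitter or certify that $\mathcal V(A)\le4\lambda\|A\|_\Gamma^2$ for all $A$.*

*Proof.* Both $\mathcal V$ and $\|\cdot\|_\Gamma^2$ are explicit quadratic forms. An approximate top generalized eigenvector gives an $A$ with $\|A\|_\Gamma\le0.9$ for which $\mathcal V(A)$ is at least half of their maximum ratio. If $\mathcal V(A)\le2\lambda$, we have the certificate.

Otherwise, round the entries of $A$. This changes $\|A\|_\Gamma$ and every value of $p_A$ by $O(n^2B^{-10})$. Taking $b$ to be the rounded mean of $p_A$ gives a splitter. ∎

Put $\delta=1/(4n)$ and $t_{\max}=\lceil\delta^{-2}\ln B\rceil\le B^4$.

**Algorithm 1** (Random filter). Start from $q_0\equiv1$. For $t=0,1,\dots$:

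1. Let $\mu_t(i)=\mu_0(i)\,q_t(x_i)\,\mathbf 1[q_t(x_i)<B]$. If $|\mu_t|<1/2$ or $t=t_{\max}$, fail.
2. Apply Lemma 5.3 to $\mu_t$. If it gives the certificate, return $q=q_t$ and $\pi=\mu_t/|\mu_t|$.
3. Otherwise let $s_t$ be the splitter, and draw a uniform sign $\xi_t$. Put $q_{t+1}(x)=q_t(x)(1+\delta\xi_ts_t(x))$ where $q_t(x)<B$, and $q_{t+1}(x)=q_t(x)$ elsewhere.

The function $q_t$ is defined on all of $\mathcal X$. It is stored as the list of splitters and signs.

### 5.2 Setup and the Entropy Cost

Let $\bar\mu_t(i)=\mu_0(i)q_t(x_i)$. Each $\bar\mu_t(i)$ is a martingale, and $0<q_t\le2B$. A step changes $|\bar\mu_t|$ by at most $B^{-5}$, so $0.99\le|\bar\mu_t|\le1.01$ throughout. Thus every restriction of $\bar\mu_t$ to a subset of $G$ is light. We call $|\bar\mu_t|-|\mu_t|$ the *discarded mass*.

Let $\theta$ be the first time at which the algorithm returns, fails, or has $\bar\mu_t(E)>10\nu$. For $t<\theta$,
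$$\mu_t(G)\ge0.4,\qquad\mu_t(E)\le0.1.\tag{1}$$
The *cost* of step $t$ is $c_t=\delta^2\int s_t^2\,d\mu_t$. Write $c_t=c_t^G+c_t^E$ for the contributions of $G$ and $E$. All sums over $t$ below run over $t<\theta$.

**Lemma 5.4.** *We have $\mathbb E\sum_tc_t^E\le2\nu\ln(2B)$. The expected discarded mass at time $\theta$ is at most $(1+\mathbb E\sum_tc_t)/\ln B$.*

*Proof.* Let $|r|\le1/2$, and multiply $q$ by $1\pm r$ with a uniform sign. The expected increase in $q\ln q$ is
$$\tfrac q2\big((1+r)\ln(1+r)+(1-r)\ln(1-r)\big)\in[qr^2/2,\ qr^2].$$
For $J\subseteq[N]$, let $\mathrm{Ent}_t(J)=\sum_{i\in J}\mu_0(i)q_t(x_i)\ln q_t(x_i)$, which starts at $0$. Summing over the steps gives
$$\tfrac12\,\mathbb E\sum_tc_t^E\le\mathbb E\,\mathrm{Ent}_\theta(E)\le\ln(2B)\,\mathbb E\,\bar\mu_\theta(E)\le\nu\ln(2B).$$
In the same way, $\mathbb E\,\mathrm{Ent}_\theta([N])\le\mathbb E\sum_tc_t$. Since $q\ln q\ge-1$, the quantity $\mathrm{Ent}_\theta([N])+1$ is at least $\ln B$ times the discarded mass. ∎

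### 5.3 The Potential of the Clean Points

For a light measure $\rho$, define
$$\Phi(\rho)=\Psi(M_\rho)+K|\rho|^2,\qquad\Psi(M)=\mathrm{tr}(M)/3-\ln\det(I+M/3).$$
The function $\Phi$ is convex. For $u\ge-0.34$, we have $0\le u-\ln(1+u)\le\min\{|u|,u^2\}$. Lemma 4.3 therefore gives $0\le\Phi\le3K$.

Let $\rho_t$ be the restriction of $\mu_t$ to $G$, and let $\rho_t^+=(1+\delta\xi_ts_t)\rho_t$. Then $\rho_{t+1}$ is obtained from $\rho_t^+$ by discarding points. The next lemma takes the place of the usual filter guarantee that more outliers than clean points are removed.

**Lemma 5.5.** *Let $t<\theta$. The expectation of $\Phi(\rho_t^+)-\Phi(\rho_t)$ over $\xi_t$ is nonnegative. If $c_t^G\ge c_t^E$, it is at least $\lambda c_t/132$.*

*Proof.* Write $s=p_A-b$ for $s_t$ and $\rho$ for $\rho_t$. Put
$$a=|\rho|,\qquad e=\int s\,d\rho,\qquad\Delta=\int s(x)(xx^T-I)\,d\rho,$$
$$\Gamma_G=3I+M_\rho,\qquad H=\Gamma_G^{-1/2}\Delta\Gamma_G^{-1/2}.$$
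Both possible values of $3I+M_{\rho_t^+}$ are positive definite, so $I\pm\delta H\succ0$. The expected increase in $\Phi$ is
$$-\tfrac12\ln\det(I-\delta^2H^2)+K\delta^2e^2\ \ge\ \delta^2\big(\tfrac12\|H\|_F^2+Ke^2\big).\tag{2}$$
This proves the first claim.

Now suppose that $c_t^G\ge c_t^E$, and let $Z=\int s^2d\mu_t\ge\lambda$. The integral of $s$ over $G\cup E$ is at most $B^{-5}$ in absolute value. Cauchy–Schwarz on $E$, together with (1), gives
$$|e|\le B^{-5}+\sqrt{0.1\cdot Z/2}\le0.3\sqrt Z.$$
Let $\bar p=\langle A,M_\rho\rangle/a$ be the mean of $p_A$ under $\rho$. Since $p_A-\bar p=s-e/a$,
$$\langle A,\Delta\rangle-\bar p\,e=\int s^2d\rho-\frac{e^2}{a}\ \ge\ \frac Z2-\frac{0.09Z}{0.4}\ \ge\ \frac Z4.\tag{3}$$

We bound the left side from above. We have $\Gamma_G\preceq\Gamma$, so $\|\Gamma_G^{1/2}A\Gamma_G^{1/2}\|_F\le\|A\|_\Gamma\le1$. Hence $|\langle A,\Delta\rangle|\le\|H\|_F$. Similarly, by Lemma 4.3,
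$$\langle A,M_\rho\rangle^2\le\|\Gamma_G^{-1/2}M_\rho\Gamma_G^{-1/2}\|_F^2=\sum_j\Big(\frac{m_j}{3+m_j}\Big)^2\le K.$$
So $|\bar p|\le2.5\sqrt K$. By (3) and Cauchy–Schwarz,
$$Z^2/16\le\big(\|H\|_F+2.5\sqrt K\,|e|\big)^2\le8.25\big(\tfrac12\|H\|_F^2+Ke^2\big).$$
Thus (2) is at least $\delta^2Z^2/132\ge\lambda c_t/132$. ∎

**Lemma 5.6.** *In every run, $\sum_t\big(\Phi(\rho_t^+)-\Phi(\rho_{t+1})\big)\le3K$.*

*Proof.* The measures $\omega_t=\rho_t^+-\rho_{t+1}$ are light, and their masses sum to at most $1.01$. The gradient of $\Psi$ at $M=M_{\rho_t^+}$ is $Q=I/3-(3I+M)^{-1}$. Its eigenvalues are $m_j/(3(3+m_j))$, which have absolute value at most $\min\{1,|m_j|\}$. So $Q$ is admissible by Lemma 4.3(2). By convexity and Lemma 4.3(1),
$$\Psi(M_{\rho_t^+})-\Psi(M_{\rho_{t+1}})\le\langle Q,M_{\omega_t}\rangle\le K|\omega_t|/4+2B^{-5}.$$
The term $K|\rho|^2$ drops by at most $2.02K|\omega_t|$. Summing over at most $B^4$ steps proves the lemma. ∎

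### 5.4 Proof of Proposition 5.2

Since $0\le\Phi\le3K$, Lemma 5.6 gives $\sum_t(\Phi(\rho_t^+)-\Phi(\rho_t))\le6K$. By Lemma 5.5, the steps with $c_t^G\ge c_t^E$ have total expected cost at most $800K/\lambda$. Every other step has $c_t\le2c_t^E$. Taking $\lambda=2\cdot10^5C_0$ and using Lemma 5.4, we get
$$\mathbb E\sum_tc_t\le800K/\lambda+4\nu\ln(2B)\le(\ln B)/50.$$

Each of the following events has probability at most $1/10$, by Markov's inequality.

- $\bar\mu_\theta(E)>10\nu$. The expectation of $\bar\mu_\theta(E)$ is at most $\nu$.
- $|\mu_\theta|<1/2$. The discarded mass then exceeds $0.49$, while its expectation is at most $1/25$.
- $\theta=t_{\max}$. The total cost is then at least $t_{\max}\lambda\delta^2\ge\ln B$.

Suppose that none of them occurs. Then the algorithm returns at time $\theta$, and $\pi$ satisfies condition (1) of Definition 5.1.

Let $\Sigma=\mathbb E_\pi xx^T$, and let $v$ be a unit vector. We have $\|vv^T\|_\Gamma=v^T\Gamma v\le3(1+v^T\Sigma v)$. The certificate bounds $\mathrm{Var}_\pi((v\cdot x)^2)$ by $8\lambda\|vv^T\|_\Gamma^2$, so
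$$\mathbb E_\pi(v\cdot x)^4\le73\lambda(1+v^T\Sigma v)^2.\tag{4}$$
Let $\Sigma_G=\int_Gxx^Td\pi$. By Cauchy–Schwarz and (4), for small enough $\nu$,
$$v^T(\Sigma-\Sigma_G)v\le\sqrt{20\nu\cdot73\lambda}\,(1+v^T\Sigma v)\le\tfrac14(1+v^T\Sigma v).$$
Therefore $\Sigma_G\preceq\Sigma\preceq\frac43\Sigma_G+\frac13I$.

The restriction of $\pi$ to $G$ is light and has mass in $[0.9,1]$. By Lemma 4.3, all but $16K$ eigenvalues of $\Sigma_G$ lie in $[0.65,1.25]$. The corresponding eigenvalues of $\Sigma$ lie in $[0.65,2]$. An approximate eigendecomposition of $\Sigma$ thus gives a rational subspace $U$, of codimension at most $16K$, whose unit vectors satisfy $1/2\le v^T\Sigma v\le3$. For these vectors, Hölder's inequality and (4) give
$$\mathbb E_\pi|v\cdot x|\ge\frac{(\mathbb E_\pi(v\cdot x)^2)^{3/2}}{(\mathbb E_\pi(v\cdot x)^4)^{1/2}}\ge\frac1{100\sqrt\lambda}=:\kappa.\qquad∎$$

## 6 Weakly Learning on a Regular Piece, via Subspace Exchange

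Fix a regular pair $(\pi,U)$. In this section, expectations and probabilities over $(x,y)$ are under $\pi$. The constant $\alpha$ is chosen in Lemma 6.2. Given $\alpha$, let
$$R=\lceil\max\{32/\kappa,\ 1000/\alpha\}\rceil,\qquad\beta=R^{-2},\qquad T=100R^4,\qquad\gamma=\frac{\beta}{8T\sqrt n}.$$

**Proposition 6.1.** *Algorithm 2 runs in polynomial time. With probability at least $0.9$, it returns a halfspace $g$ with $\mathbb E[y\,g(x)]\ge\gamma$.*

*Proof of Proposition 4.4.* Run Algorithms 1 and 2. Both succeed with probability at least $0.63$. Output
$$h(x)=B^{-1}q(x)\,\mathbf 1[q(x)<B]\,g(x).$$
Then $|h|\le1$ and $\int yh\,d\mu_0\ge\gamma/(2B)\ge B^{-2}$. The function $h$ is determined by a halfspace and at most $B^4$ signed splitters. By Fact 2.2 and the definition of a splitter, $B^{O(1)}$ bits describe it. ∎

### 6.1 Flat Vectors and Covers

Call $w$ *flat* if $\Pr[|w\cdot x|>1]\le\alpha$. Call a set of vectors *separated* if each member is at distance at least $10$ from the span of the others.

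**Lemma 6.2.** *If $\alpha$ is small enough, every separated set of flat vectors has fewer than $32K$ members.*

*Proof.* Subsets of separated sets are separated, so suppose that $w_1,\dots,w_m$ is such a set with $m=32K$. By Markov's inequality, with probability at least $1/2$, at most $2\alpha m$ of the constraints $|w_j\cdot x|\le1$ fail. The points of $G$ with this property have mass at least $1/4$.

There are at most $(e/(2\alpha))^{2\alpha m}$ possible sets of failed constraints. This is at most $B$ for a small constant $\alpha\le1/4$, because $m\le64C_0\ln B$. Hence some $r\ge m/2$ constraints hold simultaneously on a subset of $G$ with mass at least $1/(4B)$.

Condition $\pi$ on that subset. The resulting measure has weights at most $16B^3/N$, so it is light. By Lemma 4.3, its second moment matrix $\Sigma'$ has at most $4K$ eigenvalues below $1/2$. So $\Sigma'\succeq P/2$ for an orthogonal projection $P$ of corank at most $4K$. If $Y$ is the matrix whose rows are the $r$ vectors, the constraints give $\mathrm{tr}(Y\Sigma'Y^T)\le r$.

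Each diagonal entry of $(YY^T)^{-1}$ is the inverse squared distance from a row to the span of the others. (This is the identity behind the negative second moment method of [TV10].) Thus $\mathrm{tr}\,(YY^T)^{-1}\le r/100$, and at least $r/2$ eigenvalues of $Y^TY$ are at least $50$. The span of their eigenvectors meets the range of $P$ in dimension at least $r/2-4K\ge r/4$. It follows that
$$\mathrm{tr}(Y\Sigma'Y^T)\ge\tfrac12\mathrm{tr}(PY^TY)\ge\tfrac12\cdot50\cdot\tfrac r4>r,$$
which is a contradiction. ∎

**Lemma 6.3.** *Let $V$ be a rational subspace of dimension at most $48K$. In polynomial time, we can compute a list $\mathcal C\subset V$ that has the following property with probability $1-B^{-4}$. For every $u^*\in V$, some $u\in\mathcal C$ satisfies $\|u\|\le\sqrt n\|u^*\|$ and*
$$\mathbb E\big|[u\cdot x]_T-[u^*\cdot x]_T\big|\le\beta/4.\tag{5}$$

*Proof.* Cover the line by $(-\infty,-T]$, $[T,\infty)$, and a constant number of closed intervals of length at most $\beta/8$. For $u,u'\in V$, let $Z(u,u')$ be the set of $x$ for which no interval contains both $u\cdot x$ and $u'\cdot x$.

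These sets depend only on the projection of $x$ to $V$. By Fact 2.4, they have VC dimension $O(K)$. Draw $O(K)$ points from $\pi$. With probability $1-B^{-4}$, they meet every such set of measure greater than $\beta/(16T)$.

There are $2^{O(K)}$ ways to assign an interval to each drawn point. For each assignment, use linear programming to find a consistent $u\in V$ of least $\ell_\infty$-norm, if one exists, and add it to $\mathcal C$.

Given $u^*$, take the $u$ found for an assignment that $u^*$ satisfies. Then $\|u\|_\infty\le\|u^*\|_\infty$, and $Z(u,u^*)$ contains no drawn point. So the left side of (5) is at most $\beta/8+2T\cdot\beta/(16T)=\beta/4$. ∎

### 6.2 The Algorithm

**Algorithm 2** (Subspace exchange). Start from $\mathcal W=\varnothing$. Repeat the following at most $B^3$ times.

1. Let $V=U^\perp+\mathrm{span}\,\mathcal W$. If $\dim V>48K$, fail. Compute $\mathcal C$ by Lemma 6.3.
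2. Examine the halfspaces $\pm x_j$ for $j\in[n]$, and $\mathrm{sgn}(u\cdot x-b)$ for $u\in\mathcal C$ and $b\in\mathbb R$. If one has correlation at least $\gamma$ with $y$, return it.
3. For each $u\in\mathcal C$, find a $v\in V^\perp$ minimizing $\mathbb E\big|[u\cdot x]_R+v\cdot x\big|$. Let $w$ be $50(u+v)$ with each coordinate rounded to the nearest multiple of $1/n$.
4. Add to $\mathcal W$ one such $w$ that is flat and has $\mathrm{dist}(w,V)\ge20$ and $\|w\|\le200\sqrt n\,W$. If there is none, fail.
5. While some member of $\mathcal W$ is at distance less than $10$ from the span of the others, remove it.

In Step 2, only $N+1$ thresholds matter for each $u$. Step 3 is a linear program. The rounding and the norm bound keep the members of $\mathcal W$ at polynomial bit length. The running time is therefore polynomial.

Fix an iteration in which Lemma 6.3 succeeds. Let $w^*$ represent $f$ as in Fact 2.2, and write
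$$w^*=u^*+v^*,\qquad u^*\in V,\quad v^*\in V^\perp\subseteq U.$$
Let $\sigma$ be the largest number with $\Pr[|w^*\cdot x|\ge\sigma]\ge\beta$. Then $\sigma\ge1$ and $\Pr[|w^*\cdot x|>\sigma]<\beta$.

### 6.3 The Case of a Nearby Target

**Lemma 6.4.** *If $\|v^*\|\le R\sigma$, then Step 2 returns a halfspace.*

*Proof.* Rescale $w^*$ so that $\sigma=1$, and let $\psi(x)=[u^*\cdot x]_T+v^*\cdot x$. We claim that
$$f(x)\psi(x)\ge\min\{1,|w^*\cdot x|\}-8(v^*\cdot x)^2/T.\tag{6}$$
Suppose first that $|v^*\cdot x|\le T/2$. If no clipping occurs, then $\psi(x)=w^*\cdot x$. If clipping occurs, then $\psi(x)$ and $w^*\cdot x$ have the same sign and $|\psi(x)|\ge T/2\ge1$. Either way (6) holds. If instead $|v^*\cdot x|>T/2$, then $1+|\psi(x)|\le4|v^*\cdot x|\le8(v^*\cdot x)^2/T$, which again gives (6).

Taking expectations gives $\mathbb E[f\psi]\ge\beta-24R^2/T\ge3\beta/4$. Also $\mathbb E\psi^2\le4T^2$, and $y=f(x)$ on $G$. By Cauchy–Schwarz, for small enough $\nu$,
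$$\mathbb E[y\psi]\ge3\beta/4-4T\sqrt{20\nu}\ge\beta/2.$$
For the $u\in\mathcal C$ given by (5), it follows that
$$\mathbb E\big[y\,[u\cdot x]_T\big]+\mathbb E[y\,v^*\cdot x]\ge\beta/4.$$

If the second term is at least $\beta/8$, we use $\|v^*\|_1\le R\sqrt n$. Some $\pm x_j$ then has correlation at least $\beta/(8R\sqrt n)\ge\gamma$. Otherwise the first term is at least $\beta/8$. Since $[t]_T=\frac12\int_{-T}^T\mathrm{sgn}(t-b)\,db$, some $\mathrm{sgn}(u\cdot x-b)$ then has correlation at least $\beta/(8T)\ge\gamma$. ∎

### 6.4 The Case of a Distant Target

**Lemma 6.5.** *If $\|v^*\|>R\sigma$, then some $w$ computed in Step 3 meets the requirements of Step 4.*

*Proof.* Rescale $w^*$ so that $\|v^*\|=1$. This shrinks $w^*$, so $\|u^*\|\le W$. We now have $\Pr[|w^*\cdot x|>1/R]\le\beta$.

Where $|w^*\cdot x|\le1/R$, the fact that clipping is odd and $1$-Lipschitz gives
$$\big|[u^*\cdot x]_R+v^*\cdot x\big|\le1/R+\big|v^*\cdot x-[v^*\cdot x]_R\big|\le1/R+(v^*\cdot x)^2/R.$$
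Elsewhere, the left side is at most $R+|v^*\cdot x|$. Its expectation is therefore at most $4/R+\beta R+\sqrt{3\beta}\le7/R$.

Take $u\in\mathcal C$ as in Lemma 6.3. Inequality (5) remains true with $R\le T$ in place of $T$, so $\mathbb E|[u\cdot x]_R+v^*\cdot x|\le8/R$. The minimizer $v$ in Step 3 does at least as well:
$$\mathbb E\big|[u\cdot x]_R+v\cdot x\big|\le8/R.\tag{7}$$
Thus $\mathbb E|(v-v^*)\cdot x|\le16/R$. Since $v-v^*\in U$, regularity gives $\|v-v^*\|\le16/(\kappa R)\le1/2$. So $1/2\le\|v\|\le3/2$.

Rounding moves $50(u+v)$ by at most $1/2$ in $\ell_1$-norm. Hence $\mathrm{dist}(w,V)\ge24$ and $\|w\|\le200\sqrt n\,W$.

It remains to check that $w$ is flat. Suppose that $|[u\cdot x]_R+v\cdot x|\le1/100$ and $|v\cdot x|\le R/2$. Then $u\cdot x$ is not clipped, so $|w\cdot x|\le1/2+1/2=1$. By (7), regularity and Markov's inequality, one of the two conditions fails with probability at most $800/R+27/R^2\le\alpha$. ∎

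### 6.5 Proof of Proposition 6.1

With probability at least $1-1/B$, every call to Lemma 6.3 succeeds. Assume that this happens.

At the start of each iteration, $\mathcal W$ is a separated set of flat vectors. By Lemma 6.2, $|\mathcal W|<32K$, so Step 1 does not fail. By Lemmas 6.4 and 6.5, the iteration either returns a halfspace or adds a vector.

Let $\mathrm{vol}(\mathcal W)$ be the volume of the parallelepiped spanned by $\mathcal W$, with $\mathrm{vol}(\varnothing)=1$. Consider the quantity $\mathrm{vol}(\mathcal W)/10^{|\mathcal W|}$. It starts at $1$. Step 4 at least doubles it, and Step 5 does not decrease it. It never exceeds $(200\sqrt n\,W)^{32K}$. So the algorithm returns within $O(Kn\log n)\le B^3$ iterations. ∎

## A Deferred Proofs

**Proof of Lemma 4.2.** Let $A$ be admissible and write $x=(1,x')$. Then $p_A(x)=2a\cdot x'+p_{A'}(x')$, where $\|a\|\le1$ and $A'$ is a principal submatrix of $A$. By Hoeffding's inequality and Fact 2.3, the event $|p_A|>K/4$ has probability at most $4e^{-c'K}$ under the uniform distribution, for an absolute constant $c'>0$. Under $D$, its probability is at most $4\Lambda e^{-c'K}\le B^{-10}/2$ when $C_0$ is large.

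These events are unions of two halfspaces in the entries of $xx^T$, so they have VC dimension $O(n^2)$. Apply Fact 2.4 with accuracy $B^{-10}/2$. ∎

**Proof of Corollary 1.3.** Let $\varepsilon_0=\varepsilon/(4C)$. Run Theorem 1.2 on fresh samples for each noise rate $\varepsilon'=2^j\varepsilon_0\le2$. One of these rates satisfies
$$2\,\mathrm{opt}\le\varepsilon'\le\max\{4\,\mathrm{opt},\varepsilon_0\}.$$
By a Chernoff bound, the sample for that run is, with high probability, an $\varepsilon'$-corruption of a sample labeled by an optimal halfspace. Its output then has error at most $\mathrm{opt}+C\varepsilon'$. Estimate the error of every output to within $\varepsilon/4$ on a fresh sample, and return the best. Running each step with failure probability $\tau/3$ proves the claim. ∎

**Proof of Corollary 1.4.** We reduce to the cube of dimension $dr$. Map each coordinate $z_j$ to an integer $S_j$ by the quantile coupling between $\mathcal N(0,1)$ and a sum of $r$ uniform signs. Then replace $S_j$ by a uniformly random string of $r$ signs with that sum. Call the resulting randomized map $\varphi$. It sends $\mathcal N(0,I)$ to the uniform distribution, so it sends $D$ to a $\Lambda$-smooth distribution.

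Tusnády's inequality [BM89] states that $|S_j-\sqrt r\,z_j|\le2+z_j^2/4$. Under $\mathcal N(0,I)$, the differences $S_j/\sqrt r-z_j$ are therefore independent and centered, with variance $O(1/r)$.

A constant target is preserved by $\varphi$, so let $f(z)=\mathrm{sgn}(w\cdot z-b)$ with $\|w\|=1$. Define the halfspace $\tilde f=\mathrm{sgn}(\sum_jw_jS_j/\sqrt r-b)$ on the cube. By Chebyshev's inequality, the two linear forms differ by more than $r^{-1/3}$ with Gaussian probability $O(r^{-1/3})$. The event $|w\cdot z-b|\le r^{-1/3}$ also has Gaussian probability $O(r^{-1/3})$. Taking $r=\Theta((\Lambda/\varepsilon)^3)$ gives
$$\Pr_{z\sim D}[f(z)\ne\tilde f(\varphi(z))]\le\varepsilon.$$

Computing the quantiles to polynomially many bits changes $\varphi(z)$ with probability at most $\varepsilon$. So, with high probability, applying $\varphi$ to the input gives a $4\varepsilon$-corrupted sample for $\tilde f$. Let $h$ be the output of Theorem 1.2 on that sample. Then $h\circ\varphi$ has error $O(\varepsilon)$. ∎
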